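**Codimension-one subgroups and the growth gap**

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound from below the entropy of random walk on a finitely generated group in terms of the two sides of a finite cut in one of its Schreier graphs. If the graph is transient, the entropy is at least $c\sqrt n$, which is optimal, and the volume growth is at least $\exp(cn^{2/3})$. If the growth is at most $\exp(Cn^\alpha)$ with $\alpha<2/3$, every Schreier graph with more than one end is recurrent and has polynomial growth of explicitly bounded degree. This proves Grigorchuk's Gap Conjecture for every group having a multi-ended Schreier graph that is transient or whose growth is not $O(r^5)$. The result is partial: we do not settle the conjecture for all groups with a codimension-one subgroup.

## 1. Introduction

In this paper, $G$ is an infinite group with a finite symmetric generating set $S$ containing the identity $e$. We write $|g|$ for the word length and $V(n)=\#\{g:|g|\le n\}$ for the growth function. We fix a symmetric probability measure $\mu$ with support $S$ and put $\eta=\min_{s\in S}\mu(s)$. The entropy of the convolution power $\mu^{(n)}$ is
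$$H(n)=-\sum_{g}\mu^{(n)}(g)\log\mu^{(n)}(g).$$
This function is nondecreasing and subadditive, and $H(1)>0$. For real $t\ge1$, we set $H(t)=H(\lceil t\rceil)$.

Given a subgroup $K$, the Schreier graph $X=K\backslash G$ has edges $\{x,xs\}$, $s\in S$, base point $o=K$ and graph distance $d$. We set $v(r)=\#\{x:d(o,x)\le r\}$. The measure $\mu$ induces a random walk on $X$ with symmetric Markov operator
$$Pf(x)=\sum_{s\in S}\mu(s)f(xs).$$
Whether this walk is recurrent does not depend on $S$ or $\mu$, because different choices give comparable Dirichlet forms.

The letters $c,C$ denote positive constants. They may depend on $\mu$, on the cut under consideration and on the constants in the hypotheses, but not on $n$, $r$ or $t$.

### 1.1. The growth gap

By Gromov's theorem [12], groups of polynomial growth are virtually nilpotent. Grigorchuk's Gap Conjecture asserts that the same conclusion holds whenever $V$ grows strictly more slowly than $\exp(\sqrt n)$; see [11]. Known results include the following.

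* The conjecture holds for residually nilpotent groups, by Grigorchuk [10] and Lubotzky and Mann [14].
* For residually solvable groups, Wilson [20] obtained a gap with exponent $1/6$ in place of $1/2$. Eberhard and Maini [5] improved this exponent.
* For arbitrary groups, Shalom and Tao [17] obtained a gap up to $n^{(\log\log n)^c}$.
* The first Grigorchuk group has growth $\exp(n^{\alpha_0+o(1)})$ with $\alpha_0\approx0.7674$; see Erschler and Zheng [9].

The first two results rely on a supply of solvable quotients. They therefore do not apply to simple groups, which can have intermediate growth by a theorem of Nekrashevych [15]. Our hypotheses concern a single subgroup and involve no quotients.

### 1.2. Invariants associated with a cut

**Definition 1.1.** A *cut* of $X=K\backslash G$ is a partition $X=A\sqcup B$ into two infinite sets joined by finitely many edges. If a cut exists, that is, if $X$ has more than one end, then $K$ is said to have *codimension one*.

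Codimension-one subgroups are closely tied to unbounded actions on CAT(0) cube complexes; see Sageev [16]. A finitely generated group without such a subgroup is said to have Property FW; see Cornulier [4].

Given a cut, let $F$ be the finite set consisting of $o$ and the endpoints of the edges between $A$ and $B$. Put
$$v_A(r)=\#\{x\in A\setminus F: d(x,F)\le r\}.$$
Since $A$ is infinite, $v_A(r)\ge r$ for every integer $r\ge1$.

**Definition 1.2.** Let $\tau_F$ be the hitting time of $F$ for the walk on $X$. For $t\ge1$, put $\theta=t/(t+1)$ and
$$m_A(t)=\sum_{x\in A\setminus F}\mathbf E_x[\theta^{\tau_F}],$$
with the convention $\theta^\infty=0$. Define $v_B$ and $m_B$ in the same way.

If one particle starts from each point of $A\setminus F$, then $m_A(t)$ is the expected number of particles that reach $F$ by an independent geometric time of mean $t$.

### 1.3. The main results

All our results are derived from one inequality.

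**Theorem 1.3.** *Let $A\sqcup B$ be a cut of a Schreier graph of $G$. There is $c>0$ such that*
$$H(t)\ge c\,\frac{m_A(t)\,m_B(t)}{t}\qquad\text{for all }t\ge1.$$

**Theorem 1.4.** *Assume that $G$ has a transient Schreier graph with more than one end. Then, for all $n\ge1$,*
$$H(n)\ge c\sqrt n\qquad\text{and}\qquad V(n)\ge\exp(cn^{2/3}).$$

The entropy bound is attained by the lamplighter group; see Section 5.

**Theorem 1.5.** *Assume that $V(n)\le\exp(Cn^\alpha)$ for some $\alpha\in(0,2/3)$ and all $n\ge1$. Let $X$ be a Schreier graph of $G$ with more than one end. Then:*

1. *$X$ is recurrent;*
2. *$v(r)\le C r^{(2+\alpha)/(2-3\alpha)}$ for all $r\ge1$;*
3. *$v(r)\le C r^{(2+\alpha)/(2-2\alpha)}$ for infinitely many integers $r$.*

Taking $\alpha=1/2$ gives the announced cases of the Gap Conjecture.

**Corollary 1.6.** *Assume that $G$ has a Schreier graph with more than one end for which at least one of the following holds: the graph is transient; $\limsup r^{-5}v(r)=\infty$; $\lim r^{-5/2}v(r)=\infty$. Then*
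$$\limsup_{n\to\infty}\ n^{-1/2}\log V(n)=\infty .$$

Under a purely algebraic hypothesis, we obtain a gap that extends up to the exponent $2/3$.

**Corollary 1.7.** *Assume that $G$ has a codimension-one subgroup with conjugates $K_1,\dots,K_k$ whose intersection is finite. Then either $G$ is virtually nilpotent or*
$$\limsup_{n\to\infty}\frac{\log\log V(n)}{\log n}\ge\frac23 .$$

*Proof.* Suppose that the second alternative fails. Then $v$ is polynomially bounded by Theorem 1.5. Let $x_i\in X$ have stabilizer $K_i$. Each nonempty fiber of $g\mapsto(x_1g,\dots,x_kg)$ has $|K_1\cap\dots\cap K_k|$ elements. Hence $V(n)\le C\,v(n+C)^k$, and Gromov's theorem applies. ∎

If both sides of the cut are large, the exponent can exceed $2/3$.

**Theorem 1.8.** *Assume that some cut satisfies $v_A(r)\ge cr^a$ and $v_B(r)\ge cr^b$ for all $r\ge1$, where $a,b\ge1$ and $ab>1$. Put*
$$\beta=1-\frac1{1+a}-\frac1{1+b}.$$
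*Then $H(n)\ge cn^\beta$ and $V(n)\ge\exp(cn^{2\beta/(1+\beta)})$ for all $n\ge1$.*

These statements give nothing when all the multi-ended Schreier graphs of $G$ have linear growth. For recurrent graphs of small polynomial degree, the exponent they give is below $1/2$. The Gap Conjecture for general groups without Property FW is therefore not proved here.

### 1.4. Methodology

The closest earlier work is that of Erschler [7] and of Erschler and Zheng [9]. They construct measures with nontrivial Poisson boundary from transient walks on orbits, and they convert the tails of these measures into growth estimates. Amir and Virág [1] estimate the entropy of permutational wreath products through return times on a Schreier graph.

In our setting, the Poisson boundary may be trivial and no wreath product is given. The argument has three steps.

1. Small entropy forces the laws of the walks started at neighboring points to be close in Hellinger distance. Inequalities of this type are due to Erschler and Karlsson [8] and to Benjamini, Duminil-Copin, Kozma and Yadin [2]. Section 2 gives a version for the resolvent.

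2. We estimate the flux through the cut in two ways. The first step bounds it from above, and the Markov property bounds it from below. Both bounds involve the unknown probability of ending on a given side. With the Hellinger distance, this probability cancels even when it is very small. This is done in Section 3.

3. An energy estimate shows that every infinite side has $m_A(t)\ge c\sqrt t$, and that a large side gives more. Section 4 draws the consequences.

The passage between entropy and growth is classical and is recalled in the Appendix.

## 2. Entropy and the resolvent

Fix $t\ge1$ and put $\theta=t/(t+1)$. Let $N$ be independent of the walk, with $\mathbf P(N=n)=(1-\theta)\theta^n$ for $n\ge0$, so that $\mathbf EN=t$. Set $L=I-P$ and
$$Q=Q_t=\sum_{n\ge0}(1-\theta)\theta^nP^n=(I+tL)^{-1}.$$
This is a symmetric Markov kernel on $X$ with positive entries.

### 2.1. Elementary properties

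If $f\ge0$ is bounded, then $Qf\ge\theta PQf$. Since $\theta\ge1/2$, it follows that
$$Qf(x)\ge(\eta/2)^{d(x,y)}\,Qf(y),\qquad x,y\in X. \tag{2.1}$$

The strong Markov property and the lack of memory of $N$ give
$$Qf(x)\ge \mathbf E_x[\theta^{\tau_F}]\,\min_F Qf \tag{2.2}$$
and
$$Q(x,z)=\mathbf E_x[\theta^{\tau_z}]\,Q(z,z), \tag{2.3}$$
where $\tau_z$ is the hitting time of $z$.

Summing (2.3) over $x$ yields $\sum_x\mathbf E_x[\theta^{\tau_z}]=1/Q(z,z)$. As $F$ is finite, $m_A(t)$ and $m_B(t)$ are finite. As $o\in F$, we also obtain
$$\frac1{Q_t(o,o)}\le|F|+m_A(t)+m_B(t). \tag{2.4}$$

### 2.2. A gradient estimate

Define $\varepsilon(t)>0$ by
$$\varepsilon(t)^2=\frac{4H(t)}{\eta\, t}.$$

**Lemma 2.1.** *For every bounded $f\ge0$ on $X$ and all $x,y\in X$,*
$$\bigl|\sqrt{Qf(x)}-\sqrt{Qf(y)}\bigr|\le\varepsilon(t)\,d(x,y)\,\|f\|_\infty^{1/2}.$$

*Proof.* For probability vectors $p,q$, put $h(p,q)=\|\sqrt p-\sqrt q\|_2$. By Jensen's inequality, the relative entropy satisfies
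$$D(p\,\|\,q)\ge-2\log\sum\sqrt{pq}\ \ge\ h(p,q)^2.$$
The measure $\mu^{(n+1)}$ is the mixture of the translates $\delta_s*\mu^{(n)}$ with weights $\mu(s)$. Therefore
$$H(n+1)-H(n)=\sum_{s\in S}\mu(s)\,D(\delta_s*\mu^{(n)}\,\|\,\mu^{(n+1)}).$$
For $s\ne e$, keep the terms indexed by $s$ and $e$, and use the triangle inequality for $h$. This gives
$$h(\delta_s*\mu^{(n)},\mu^{(n)})^2\le\frac2\eta\,\bigl(H(n+1)-H(n)\bigr).$$

Summation by parts, followed by the subadditivity bound $H(N)\le(1+N/t)H(t)$, shows that
$$\mathbf E[H(N+1)-H(N)]=\frac{\mathbf EH(N)}t\le\frac{2H(t)}t .$$
Let $(W_n)$ be the random walk on $G$ started at $e$. By the last two displays, the laws of $(N,sW_N)$ and $(N,W_N)$ are at $h$-distance at most $\varepsilon(t)$.

By the Cauchy–Schwarz inequality, $h$ does not increase under taking image measures. Applying the map $(n,g)\mapsto xg$, we get $h(Q(xs,\cdot),Q(x,\cdot))\le\varepsilon(t)$. Hence
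$$h(Q(x,\cdot),Q(y,\cdot))\le\varepsilon(t)\,d(x,y).$$
Finally, $\sqrt{Qf(x)}$ is the $\ell^2$ norm of $\sqrt f\,\sqrt{Q(x,\cdot)}$, so the lemma follows from the triangle inequality. ∎

## 3. The flux through a cut

### 3.1. Proof of Theorem 1.3

Put $\varphi=Q\mathbf 1_A$ and $\psi=Q\mathbf 1_B=1-\varphi$. Both functions are positive. Since $Q$ is symmetric, we may define
$$J=\sum_{x\in A,\ y\in B}Q(x,y)=\sum_{y\in B}\varphi(y)=\sum_{x\in A}\psi(x).$$
This number is finite, because $\varphi-\mathbf 1_A=-tQL\mathbf 1_A$ and $L\mathbf 1_A$ has finite support.

By (2.1), the values of $\varphi$ on $F$ are comparable to $\varphi(o)$, with constants independent of $t$. The same is true of $\psi$.

*Lower bound.* Apply (2.2) to $\mathbf 1_A$ and sum over $B\setminus F$. Then apply it to $\mathbf 1_B$ and sum over $A\setminus F$. We get
$$J\ge c\,\varphi(o)\,m_B(t)\qquad\text{and}\qquad J\ge c\,\psi(o)\,m_A(t).$$
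Multiplying these inequalities gives
$$J^2\ge c\,\varphi(o)\psi(o)\,m_A(t)\,m_B(t). \tag{3.1}$$

*Upper bound.* On $B$, we have $\varphi=-tL\varphi$. Sum this identity over $B$. The sums converge absolutely and the contributions of the edges inside $B$ cancel, so
$$J=t\sum_{x\in A,\ y\in B}P(x,y)\bigl(\varphi(x)-\varphi(y)\bigr).$$
The nonzero terms have $x,y\in F$ and $d(x,y)=1$. For these, Lemma 2.1 gives
$$|\varphi(x)-\varphi(y)|\le\varepsilon(t)\bigl(\sqrt{\varphi(x)}+\sqrt{\varphi(y)}\bigr)\le C\varepsilon(t)\sqrt{\varphi(o)}.$$
Since $|\varphi(x)-\varphi(y)|=|\psi(x)-\psi(y)|$, the same bound holds with $\psi(o)$ in place of $\varphi(o)$. Moreover, $\min\{\varphi(o),\psi(o)\}\le2\varphi(o)\psi(o)$. Thus
$$J^2\le C\,t^2\varepsilon(t)^2\,\varphi(o)\psi(o). \tag{3.2}$$

Comparing (3.1) with (3.2) and cancelling $\varphi(o)\psi(o)$, we obtain $m_A(t)m_B(t)\le CtH(t)$. ∎

### 3.2. The contribution of one side

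**Lemma 3.1.** *For all $t\ge1$ and all integers $r\ge1$,*
$$m_A(t)\ge\min\Bigl\{\frac{v_A(r)}2,\ \frac{\eta t}{4r}\Bigr\}.$$
*In particular, $m_A(t)\ge\eta\sqrt t/8$. The same statements hold for $B$.*

*Proof.* Put $A'=A\setminus F$ and $w(x)=\mathbf E_x[\theta^{\tau_F}]$. The function $w$ is summable, equals $1$ on $F$, and satisfies $tLw=-w$ on $A'$. Every neighbor of a point of $A'$ lies in $A'\cup F$.

Set
$$\Phi=\sum_{x\in F,\ y\in A'}P(x,y)(1-w(y)),\qquad \mathcal E=\sum_{\{x,y\}}P(x,y)(w(x)-w(y))^2,$$
where the second sum runs over the edges that meet $A'$. Grouping terms by edges gives
$$\sum_{A'}Lw=-\Phi,\qquad \sum_{A'}w\,Lw=\mathcal E-\Phi .$$
It follows that $m_A(t)=t\Phi$ and
$$m_A(t)=t\mathcal E+\sum_{A'}w^2\ge t\mathcal E .$$

If $w\ge1/2$ at all the points counted by $v_A(r)$, then $m_A(t)\ge v_A(r)/2$. Otherwise, choose such a point $x$ with $w(x)<1/2$, and a shortest path from $F$ to $x$. This path has at most $r$ edges, and each of them meets $A'$. By the Cauchy–Schwarz inequality, $\mathcal E\ge\eta/(4r)$. This proves the first assertion.

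For the second, take $r=\lceil\sqrt t\,\rceil\le2\sqrt t$ and use $v_A(r)\ge r$. ∎

**Proposition 3.2.** *If $X$ has more than one end, then*
$$H(t)\ge\frac{c}{\sqrt t\;Q_t(o,o)}\qquad\text{for all }t\ge1.$$

*Proof.* By Lemma 3.1, the smaller of $m_A(t)$ and $m_B(t)$ is at least $\eta\sqrt t/8$. In particular, both are at least $\eta/8$. Hence (2.4) shows that the larger is at least $c/Q_t(o,o)$. Now apply Theorem 1.3. ∎

## 4. Applications: lower bounds on entropy and growth

### 4.1. Transient graphs and large sides

*Proof of Theorem 1.4.* Transience gives
$$Q_t(o,o)\le\frac1{t+1}\sum_{n\ge0}P^n(o,o)\le \frac Ct .$$
Proposition 3.2 then yields $H(t)\ge c\sqrt t$. The growth estimate follows from Proposition A.1(2) with $\beta=1/2$. ∎

*Proof of Theorem 1.8.* Lemma 3.1 with $r=\lceil t^{1/(1+a)}\rceil$ gives $m_A(t)\ge ct^{a/(1+a)}$. Likewise, $m_B(t)\ge ct^{b/(1+b)}$. By Theorem 1.3, $H(t)\ge ct^\beta$. The hypothesis $ab>1$ means that $\beta>0$, so Proposition A.1(2) applies. ∎

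### 4.2. Proof of Theorem 1.5

Assertion (1) follows from Theorem 1.4. For the other two, fix a cut and put $\beta=\alpha/(2-\alpha)<1/2$. By Proposition A.1(1),
$$H(t)\le Ct^\beta,\qquad t\ge1. \tag{4.1}$$

To prove (2), fix an integer $r\ge1$ and take $t=r\,v_A(r)$. Lemma 3.1 gives $m_A(t)\ge\eta v_A(r)/4$ and $m_B(t)\ge\eta\sqrt t/8$. Theorem 1.3 and (4.1) then show that
$$c\,\bigl(v_A(r)/r\bigr)^{1/2}\le H(t)\le C\bigl(r\,v_A(r)\bigr)^\beta .$$
Hence $v_A(r)\le Cr^{(1+2\beta)/(1-2\beta)}$, and the same holds for $v_B$. Assertion (2) follows, since $v(r)\le|F|+v_A(r)+v_B(r)$ and
$$\frac{1+2\beta}{1-2\beta}=\frac{2+\alpha}{2-3\alpha}.$$

To prove (3), put $R(t)=tQ_t(o,o)$. Differentiating the operator $t(I+tL)^{-1}$ gives
$$R'(t)=Q_t^2(o,o),$$
where $Q_t^2$ is the square of the operator $Q_t$. By Proposition 3.2 and (4.1), we have $R(t)\ge ct^{2\kappa}$ with $\kappa=(1-2\beta)/4>0$.

If $tR'(t)<\kappa R(t)$ held for all large $t$, we would have $R(t)\le Ct^\kappa$, a contradiction. Hence there are arbitrarily large $t$ for which
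$$Q_t^2(o,o)\ge\kappa\,Q_t(o,o). \tag{4.2}$$

Fix such a $t$ and apply Lemma 2.1 to $f=Q(\cdot,o)$. By (2.3), $\|f\|_\infty=Q(o,o)$. Together with (4.2), this gives
$$Q^2(x,o)\ge\frac\kappa4\,Q(o,o)\qquad\text{whenever }d(x,o)\le\frac{\sqrt\kappa}{2\varepsilon(t)}.$$
By (4.1), this applies throughout the ball of radius $r=\lfloor c_0t^{(1-\beta)/2}\rfloor$ about $o$, for a suitable $c_0>0$. Since $\sum_xQ^2(x,o)=1$, Proposition 3.2 gives, for large $t$,
$$v(r)\le\frac4{\kappa\,Q(o,o)}\le C\sqrt t\,H(t)\le Ct^{1/2+\beta}\le Cr^{(1+2\beta)/(1-\beta)}.$$
The last exponent equals $(2+\alpha)/(2-2\alpha)$. As $r\to\infty$ with $t$, this proves (3). ∎

## 5. The case of the lamplighter group

Let $G=(\mathbb Z/2\mathbb Z)\wr\mathbb Z$, generated by the unit moves of the lamplighter and the switch at its current position. Let $K$ be the subgroup of lamp configurations supported on the negative integers. A point of $K\backslash G$ is a pair $(\xi,p)$, where $\xi$ is a finitely supported configuration on $\{0,1,\dots\}$ and $p\in\mathbb Z$ is the position of the lamplighter.

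The set $A=\{(0,p):p<0\}$ is a ray, attached to its complement by a single edge. Thus $K$ has codimension one.

The pairs $(\xi,p)$ with $p\ge0$ and $\operatorname{supp}\xi\subset[0,p]$ span a tree. In this tree, a vertex with $\xi(p)=0$ has two children, obtained by switching or by moving right. A vertex with $\xi(p)=1$ has one child, obtained by moving right. This is a binary tree in which some edges have been subdivided once, so $X$ is transient.

It is well known that $H(n)$ is of order $\sqrt n$ on this group; see [6, 13]. Hence the entropy estimate of Theorem 1.4 cannot be improved. We do not know whether the exponent $2/3$ in its growth estimate is optimal.

## Appendix: Entropy and volume growth

The following comparison is standard; see [6, 18]. We use the inequality of Varopoulos [18] and Carne [3], also proved in [19], in the form
$$\mu^{(n)}(g)\le2\exp\bigl(-|g|^2/(2n)\bigr),\qquad g\in G,\ n\ge1.$$

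**Proposition A.1.**

1. *If $V(r)\le\exp(Cr^\alpha)$ for some $\alpha\in(0,1)$ and all $r\ge1$, then $H(n)\le Cn^{\alpha/(2-\alpha)}$ for all $n\ge1$.*
2. *If $H(n)\ge cn^\beta$ for some $\beta\in(0,1]$ and all $n\ge1$, then $V(r)\ge\exp(cr^{2\beta/(1+\beta)})$ for all $r\ge1$.*

*Proof.* Taking logarithms in the Varopoulos–Carne inequality and averaging, we get
$$\mathbf E|W_n|^2\le2n\,(H(n)+\log2).$$
Let $r_n$ be the least integer whose square is at least the right-hand side. Then $\mathbf E|W_n|\le r_n\le C\sqrt{nH(n)}$.

The variable $|W_n|$ takes at most $n+1$ values. By submultiplicativity, $\log V(k)\le(1+k/r_n)\log V(r_n)$ for all $k$. Conditioning on $|W_n|$ therefore gives
$$H(n)\le\log(n+1)+\mathbf E\log V(|W_n|)\le\log(n+1)+2\log V(r_n). \tag{A.1}$$

In case (1), this yields $H(n)\le\log(n+1)+C(nH(n))^{\alpha/2}$, and the claim follows.

In case (2), we have $n\le CH(n)^{1/\beta}$, so $r_n\le CH(n)^{(1+\beta)/(2\beta)}$. For large $n$, (A.1) then gives
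$$\log V(r_n)\ge H(n)/4\ge c\,r_n^{2\beta/(1+\beta)}.$$
The sequence $(r_n)$ is nondecreasing and unbounded, and $r_{n+1}\le2r_n$ because $H(n+1)\le2H(n)$. By monotonicity of $V$, the estimate extends to all large $r$. Since $V(1)\ge2$, it holds for all $r\ge1$ after decreasing $c$. ∎
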